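\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,top=1in,right=1in,bottom=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ch}{\mathcal{C}}
\def\ep{\varepsilon}
\def\vf{\varphi}
\def\Om{\Omega}

\title{Sharp higher integrability of two-dimensional quasiregular curves, and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By Astala's theorem, the derivative of a planar $K$-quasiregular mapping lies locally in weak $L^{2K/(K-1)}$. Quasiregular curves are the analogue of these mappings in which the target has higher dimension and the area form is replaced by a calibration. They are known to satisfy a reverse H\"older inequality, but the best exponent has not been determined. We find it for all curves with two-dimensional domain. For every constant $2$-form on $\R^m$, in particular for the symplectic form, the derivative of a $K$-quasiregular curve lies locally in weak $L^{2K/(K-1)}$, with a bound that depends only on $K$. The exponent is sharp for every form.

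We apply this to the distortion of area and of Hausdorff dimension, and to Cauchy--Riemann systems with measurable coefficients.

The proof uses a Bellman function defined by an optimal Lipschitz truncation. It involves neither holomorphic motions nor singular integrals, and for $m=2$ it gives a new proof of Astala's exponent.
\end{abstract}

\section{Definitions and Main Results.}

Let $\omega$ be a $2$-form on $\R^m$ with constant coefficients. For a linear map $A\colon\R^2\to\R^m$ we write $|A|$ for its operator norm and put
$$
J(A):=\omega(Ae_1,Ae_2).
$$
We always normalize $\omega$ to have comass one, that is, $\max_{|A|=1}J(A)=1$. The average of a function $\vf$ over a disc $B$ is denoted by $m_B\vf$.

Let $\Om\subset\R^2$ be open and $K\geqslant1$. A map $f\in W^{1,2}_{loc}(\Om,\R^m)$ is a \textit{$K$-quasiregular $\omega$-curve} if
\begin{equation}\label{def}
|Df|^2\;\leqslant\;K\,J(Df)\qquad\text{almost everywhere.}
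\end{equation}
Quasiregular curves were introduced by Pankka \cite{Pa}, for $n$-forms and $n$-dimensional domains. For $m=2$ they are the quasiregular mappings of the plane. For the symplectic form and $K=1$ they are the holomorphic curves.

The derivative of a quasiregular mapping is integrable to a power higher than the natural one. This goes back to Bojarski \cite{Bo} in the plane and to Gehring \cite{Ge} in space. Astala \cite{As} found the best planar exponent, $2K/(K-1)$. Very recently Agazzi et al.\ \cite{Ag} computed the $L^q$ norm of the Beurling--Ahlfors transform, and Huang et al.\ \cite{Hu} adapted their method to obtain the exponent $nK/(K-1)$ for mappings between spaces of the same dimension $n$.

Less is known about curves. Onninen and Pankka \cite{OP} proved H\"older continuity and showed that the derivative is integrable to some power above the natural one. Ikonen \cite{Ik} established the sharp H\"older exponent. To our knowledge the sharp integrability exponent has remained open, already for two-dimensional symplectic curves.

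Does the extra room in the target allow worse singularities than those of planar mappings? We show that it does not.

\begin{theorem}[Main result 1: Astala's exponent for curves]\label{main}
Let $K>1$ and $p=\frac{2K}{K-1}$, and let $f\colon\Om\to\R^m$ be a $K$-quasiregular $\omega$-curve. Then for every disc $B$ with $2B\Subset\Om$,
\begin{equation}\label{weak}
\sup_{t>0}\;t^p\,\frac{|\{x\in B\colon |Df(x)|>t\}|}{|B|}\;\leqslant\;C\left(m_{2B}|Df|^2\right)^{p/2},
\end{equation}
where $C$ depends only on $K$. In particular, $f\in W^{1,q}_{loc}$ for every $q<p$.

For every $\omega$ there is a $K$-quasiregular $\omega$-curve that does not belong to $W^{1,p}_{loc}$.
\end{theorem}

The proof is in Section \ref{s:main}. Its first step is an inequality for arbitrary maps, in which the failure of \eqref{def} is measured by
$$
\E(A):=\Big(\tfrac1K|A|^2-J(A)\Big)_+ .
$$

\begin{theorem}[Main result 2: a priori estimate]\label{apriori}
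Let $K>1$ and $2\leqslant q<\frac{2K}{K-1}$. Every compactly supported $g\in W^{1,q}(\R^2,\R^m)$ satisfies
\begin{equation}\label{ap}
\int|Dg|^q\;\leqslant\;C(K,q)\int\E(Dg)^{q/2}.
\end{equation}
The constant stays bounded when $q$ ranges over a compact subset of $(2,\frac{2K}{K-1})$.
\end{theorem}

This theorem is proved in Section \ref{s:apriori}.

\begin{remark}\label{red}
It suffices to treat $\C^N$ with the real inner product $u\cdot v$ and the symplectic form
$$
\omega(u,v)=(iu)\cdot v.
$$
Indeed, after adding a coordinate if $m$ is odd, any $\omega$ of comass one equals $\sum c_j\,dx_j\wedge dy_j$ in suitable orthonormal coordinates, with $0\leqslant c_j\leqslant1$. The isometric embedding
$$
z_j\mapsto\Big(\sqrt{(1+c_j)/2}\;z_j,\ \sqrt{(1-c_j)/2}\;\bar z_j\Big)
$$
pulls the symplectic form back to $\omega$. All estimates are proved in this setting, with constants independent of $N$.
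\end{remark}

{\bf Curves and mappings compared.} If $\omega=dx_1\wedge dx_2$, then the first two coordinates of $f$ form a $K$-quasiregular mapping, and Theorem \ref{main} follows from \cite{As}. The coordinates of a symplectic curve need not be quasiregular. For example, with $k=\frac{K-1}{K+1}$, the curve $z\mapsto(z,\sqrt k\,\bar z)$ satisfies \eqref{def} with equality.

This example also shows that the inequality $|\bar\partial f|\leqslant\sqrt k\,|\partial f|$, which follows from \eqref{def}, cannot be improved. Combining that inequality with the sharp norm of the Beurling--Ahlfors transform from \cite{Ag} leads to the range $q<1+k^{-1/2}$. Theorem \ref{main} gives $q<1+k^{-1}$.

\begin{remark}
Burkholder's function $\big(\frac q2J(A)-(\frac q2-1)|A|^2\big)|A|^{q-2}$, $q>2$, which governs the case of mappings, is not rank-one concave when $N\geqslant2$. The maps with $Ae_1=(1,0)$ and $Ae_2=(i\rho\cos\beta,\rho\sin\beta)$ differ from one another by maps of rank one. For $\rho>1$ the function equals $\frac q2\rho^{q-1}\cos\beta-(\frac q2-1)\rho^q$ on them. As $\rho\downarrow1$, its Hessian determinant in the Cartesian variables $(\rho\cos\beta,\rho\sin\beta)$ tends to a positive multiple of $(q-1)(1-\cos\beta)^2-\sin^2\beta$. This is negative for small $\beta\ne0$.
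\end{remark}

\begin{remark}
We do not determine the sharp exponent for curves whose domain has dimension $n\geqslant3$. Our proof uses that the Jacobian of a family of segments is affine along each segment, and this is special to $n=2$.
\end{remark}

{\bf Two technical lemmas.} Lipschitz truncation is a classical route to higher integrability; see Lewis \cite{Le}. The proofs in \cite{Ag,Hu} truncate at all levels by means of an $L^2$ projection. We also work at all levels, but we optimize over the set on which the map is changed. The following two lemmas control the cost of lowering the level.

We identify $\R^2$ with $\C$ and write $u\wedge v=(iu)\cdot v$ for the determinant. For $L>1$ put $p_L=\frac{2L}{L-1}$.

\begin{lemma}\label{alg}
Let $A\colon\R^2\to\C^N$ be real-linear with $|A|<1$, and let $\lambda\leqslant1$ satisfy
$$
\lambda\geqslant|A|^2,\qquad \big(1+\tfrac1L\big)\lambda\geqslant|A|^2+J(A).
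$$
Let $e\in\R^2$ and $w\in\C^N$ be unit vectors, and let $v\in\R^2$ satisfy $e\wedge v\geqslant0$ and $e\cdot v=w\cdot Av$. Then
$$
(1-\lambda)\,(e\wedge v)\;\leqslant\;p_L\,(1-w\cdot Ae)\,\big(e\wedge v-\omega(w,Av)\big).
$$
\end{lemma}

Next, let $g\in C_c^\infty(\R^2,\C^N)$, and let $\lambda$ be a continuous compactly supported function such that, for some $\eta>0$,
\begin{equation}\label{lam}
\lambda\geqslant(1+\eta)|Dg|^2,\qquad\big(1+\tfrac1L\big)\lambda\geqslant|Dg|^2+J(Dg).
\end{equation}
A bounded open set $U$ is called \textit{$t$-admissible} if $\lambda\leqslant t^2$ on $\R^2\setminus U$ and the restriction of $g$ to $\R^2\setminus U$ is $t$-Lipschitz.

\begin{lemma}\label{cover}
Let $U$ be $t$-admissible. For all small $\delta>0$ there are $(1-\delta)t$-admissible sets $U_\delta\supset U$ such that
$$
\limsup_{\delta\to0}\;\frac1\delta\int_{U_\delta\setminus U}(t^2-\lambda)\;\leqslant\;p_L\int_U\big(t^2-J(Dg)\big).
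$$
\end{lemma}

The lemmas are proved in Sections \ref{s:alg} and \ref{s:cover}. Here is the idea behind the second one. The Lipschitz constant can only be lowered by removing points near the ends of the segments on which it is attained. Every $t$-Lipschitz extension is affine on these segments, so its Jacobian there is determined by the data at the ends. Lemma \ref{alg} says that the amount by which this Jacobian falls short of $t^2$ pays for the removal. The geometric description of the segments follows the theory of transport rays; see \cite{CFM} for scalar maps and \cite{Ci} for vector-valued ones.

\section{Applications.}

\subsection{Distortion of area and of dimension}
The following bounds are due to Astala \cite{As} for planar mappings. His examples, placed in a plane on which $\omega$ is the area form, show that the exponents are sharp for every $\omega$.

\begin{corollary}
Let $f$ be the continuous representative of a $K$-quasiregular $\omega$-curve, $K>1$. If $2B\Subset\Om$ and $E\subset B$ is measurable, then
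$$
\int_E|Df|^2\;\leqslant\;C(K)\Big(\frac{|E|}{|B|}\Big)^{1/K}\int_{2B}|Df|^2.
$$
If $E\subset\Om$ has Hausdorff dimension $d$, then $\dim f(E)\leqslant\dfrac{2Kd}{2+(K-1)d}$.
\end{corollary}

\begin{proof}
The first bound follows by integrating \eqref{weak}, since $1-2/p=1/K$. A continuous $W^{1,q}_{loc}$ map of a planar domain, $q>2$, sends sets of dimension $d$ to sets of dimension at most $qd/(q-2+d)$; see \cite{Ka}. Let $q\uparrow p$.
\end{proof}

\subsection{Curves in manifolds}
Let $\omega$ now be a continuous non-vanishing $2$-form on a Riemannian manifold $M$, with pointwise comass $\|\omega\|$. As in \cite{Pa}, a continuous map $f\in W^{1,2}_{loc}(\Om,M)$ is a $K$-quasiregular $\omega$-curve if $(\|\omega\|\circ f)\,|Df|^2\leqslant K\star f^*\omega$ almost everywhere.

\begin{corollary}
Every such curve belongs to $W^{1,q}_{loc}$ for all $q<\frac{2K}{K-1}$.
\end{corollary}

\begin{proof}
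Fix $x_0\in\Om$ and $K'>K$, and choose coordinates in which the metric is Euclidean at $f(x_0)$. By continuity, $f$ is $K'$-quasiregular near $x_0$ for the normalized constant form obtained by freezing $\omega$ at $f(x_0)$. Apply Theorem \ref{main} and let $K'\downarrow K$.
\end{proof}

\subsection{Cauchy--Riemann systems with measurable coefficients}
Let $I(z)$, $z\in\Om$, be a measurable field of real-linear maps of $\C^N$ with $I(z)^2=-\mathrm{Id}$. Suppose that the symplectic form tames it uniformly:
$$
|\xi|^2\leqslant K\,\omega(\xi,I(z)\xi)\qquad\text{for all }\xi\in\C^N.
$$

\begin{corollary}
If $K>1$, every $W^{1,2}_{loc}$ solution of $\partial_yf=I(z)\,\partial_xf$ satisfies \eqref{weak}.
\end{corollary}

\begin{proof}
For every unit vector $e$ we have $Df\,(ie)=I\,Df\,e$. Hence $J(Df)=\omega(Df\,e,I\,Df\,e)\geqslant|Df\,e|^2/K$, which is \eqref{def}.
\end{proof}

\section{Proofs.}

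\subsection{Proof of Theorem \ref{apriori}}\label{s:apriori}
We take Lemma \ref{cover} for granted until Section \ref{s:cover}. Fix $g\in C_c^\infty(\R^2,\C^N)$ and abbreviate $J=J(Dg)$, $\E=\E(Dg)$. Put
$$
\Theta=\max\{J,\,|Dg|^2/K\}=J+\E,\qquad V(t)=|\{|Dg|\geqslant t\}|.
$$
For $L>K$ define
$$
\mu_L=\frac{L(K+1)}{L+1},\qquad q_L=2+\frac{2(L+1)}{(L-1)(K+1)},\qquad \ep_L=\frac{L-K}{2L(K+1)}.
$$
The number $\mu_L$ increases with $L$ and lies in $(K,K+1)$. The number $q_L$ decreases from $\frac{2K}{K-1}$ to $2+\frac2{K+1}$. The function $\lambda=\mu_L\Theta$ satisfies \eqref{lam}, because $\mu_L>K$ and $(1+\frac1L)\mu_L=K+1$. Admissibility below refers to this $\lambda$.

Our Bellman function is
$$
\B_L(t)=\sup\Big\{\int_U(\mu_L\Theta-t^2)\colon\ U\text{ is $t$-admissible}\Big\},\qquad t>0.
$$
We measure its growth as the level decreases by
$$
\D\B_L(t)=\liminf_{\delta\downarrow0}\frac{\B_L((1-\delta)t)-\B_L(t)}{\delta}.
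$$

\begin{lemma}\label{bell}
The function $\B_L$ has the following properties.

(1) It is finite and upper semicontinuous, and the supremum is attained. Also $\B_L\leqslant\mu_L\int\Theta$, and $\B_L(t)=0$ for large $t$.

(2) If $U$ is a maximizer for $\B_L(t)$, then $|U|\geqslant V(t)$ and
\begin{align}
\D\B_L(t)&\geqslant\frac2{L-1}\Big(L\int_U\Theta-t^2|U|\Big)-p_L\int_U\E\label{d1}\\
&=(q_L-2)\B_L(t)+p_L\Big(2\ep_Lt^2|U|-\int_U\E\Big).\label{d2}
\end{align}

(3) Let $0<a<b$ and $\gamma\in\R$, and let $\rho$ be bounded and left-continuous. If $\D\B_L\geqslant\gamma\B_L+\rho$ on $(a,b]$, then
$$
a^\gamma\B_L(a)\geqslant b^\gamma\B_L(b)+\int_a^bt^{\gamma-1}\rho(t)\,dt.
$$
\end{lemma}

\begin{proof}
(1) Let $g$ be supported in $B(0,R)$, and let $B'$ be an open disc centered at $0$ of radius at least $R+\|g\|_\infty/t$. Then $|g(x)-g(y)|\leqslant t|x-y|$ for all $x\in\R^2$ and $y\notin B'$. So $B'$ is $t$-admissible. Moreover, replacing a $t$-admissible $U$ by $U\cap B'$ keeps it admissible and does not decrease the integral.

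Now let $t_k\to t$, and let $U_k$ be $t_k$-admissible subsets of one such disc $B'$. Along a subsequence, the compact sets $\overline{B'}\setminus U_k$ converge in the Hausdorff metric to $\overline{B'}\setminus U$, where $U\subset B'$ is $t$-admissible. We have
$$
\int_{U_k}(\lambda-t_k^2)=\int_{B'}(\lambda-t_k^2)+\int_{B'\setminus U_k}(t_k^2-\lambda)_+,
$$
and $\limsup\chi_{B'\setminus U_k}\leqslant\chi_{B'\setminus U}$ pointwise. By the reverse Fatou lemma, the upper limit of these integrals is at most $\int_U(\lambda-t^2)$. This gives both attainment and upper semicontinuity. The upper bound is obvious. If $t^2\geqslant\max\lambda$, the empty set is admissible and optimal.

(2) If $|Dg(x)|\geqslant t$, then $\lambda(x)>t^2$, so $x\in U$. Thus $|U|\geqslant V(t)$. With the sets $U_\delta$ of Lemma \ref{cover},
$$
\B_L((1-\delta)t)\geqslant\B_L(t)+(2\delta-\delta^2)t^2|U|-\int_{U_\delta\setminus U}(t^2-\lambda).
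$$
Hence $\D\B_L(t)\geqslant(2-p_L)t^2|U|+p_L\int_UJ$. Since $J=\Theta-\E$, this is \eqref{d1}. Substituting $\mu_L\int_U\Theta=\B_L(t)+t^2|U|$ gives \eqref{d2}.

(3) For $\ep>0$ consider the function
$$
\psi(t)=t^\gamma\B_L(t)-\int_t^bs^{\gamma-1}\rho(s)\,ds+\ep(b-t).
$$
It is upper semicontinuous, so it attains its maximum on $[a,b]$. By the hypothesis, for each $t\in(a,b]$ we have $\psi(s)>\psi(t)$ when $s<t$ is close to $t$. So the maximum is at $a$, and $\psi(a)\geqslant\psi(b)$. Let $\ep\to0$.
\end{proof}

We can now prove \eqref{ap}. Write $q=q_L$ and $\ep=\ep_L$. Since $\int_U\E\leqslant\ep t^2|U|+\int(\E-\ep t^2)_+$, formula \eqref{d2} gives
$$
\D\B_L(t)\geqslant(q-2)\B_L(t)+p_L\Big(\ep t^2V(t)-\int(\E-\ep t^2)_+\Big).
$$
The function $V$ is left-continuous, so part (3) applies. Take $b$ large and let $a\to0$. As $\B_L$ is bounded above, we obtain
$$
\ep\int_0^\infty t^{q-1}V(t)\,dt\;\leqslant\;\int_0^\infty t^{q-3}\int(\E-\ep t^2)_+\,dx\,dt.
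$$
Evaluating both sides,
$$
\int|Dg|^q\;\leqslant\;\frac{2}{q-2}\,\ep^{-q/2}\int\E^{q/2}.
$$
This proves \eqref{ap} for $2+\frac2{K+1}<q<2+\frac2{K-1}$, with a constant continuous in $q$.

Any smaller $q>2$ lies in the corresponding interval for some $K'>K$, and replacing $K$ by $K'$ does not increase $\E$. So \eqref{ap} holds, with a locally bounded constant, on all of $(2,\frac{2K}{K-1})$. For $q=2$ it follows from $\int J(Dg)=0$. Finally,
\begin{equation}\label{Elip}
|\E(A)-\E(A')|\leqslant2(|A|+|A'|)\,|A-A'|,
\end{equation}
so the estimate extends by mollification to all compactly supported $g\in W^{1,q}$. \qed

\subsection{Proof of Theorem \ref{main}}\label{s:main}

\subsubsection{Exponents below $p$}
We use a continuity argument in the exponent, as in Iwaniec \cite{Iw}. We need the local form of Gehring's lemma \cite[Chapter V]{Gi}. It states that if $1\leqslant s<q$ and a nonnegative $F\in L^q_{loc}(\Om)$ satisfies $(m_BF^q)^{1/q}\leqslant C(m_{2B}F^s)^{1/s}$ whenever $2B\Subset\Om$, then $F\in L^{q'}_{loc}(\Om)$ for some $q'>q$.

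Suppose that $f\in W^{1,q}_{loc}$ for some $q\in[2,p)$. Let $\vf$ be a standard cutoff function for $B\subset2B$, and put $g=\vf\,(f-m_{2B}f)$. Then $Dg=\vf\,Df+H$, where $|H|=|\nabla\vf|\,|f-m_{2B}f|$. Since $\E(\vf\,Df)=0$, inequality \eqref{Elip} gives
\begin{equation}\label{cut}
\E(Dg)\leqslant4(|Dg|+|H|)\,|H|.
\end{equation}
By Theorem \ref{apriori} and H\"older's inequality, $\|Dg\|_q\leqslant C\|H\|_q$. The Sobolev--Poincar\'e inequality, with $s=\frac{2q}{q+1}\in(\frac{2q}{q+2},2)$, now yields
\begin{equation}\label{rh}
\big(m_B|Df|^q\big)^{1/q}\leqslant C\big(m_{2B}|Df|^s\big)^{1/s}\leqslant C\big(m_{2B}|Df|^2\big)^{1/2}.
\end{equation}
The constant depends only on $K$ and $q$, and is locally bounded for $q\in(2,p)$.

Let $q^*$ be the supremum of those $q<p$ for which $f\in W^{1,q}_{loc}$. Gehring's lemma with $q=2$ shows that $q^*>2$. Suppose that $q^*<p$. Letting $q\uparrow q^*$ in \eqref{rh}, we find that $f\in W^{1,q^*}_{loc}$. Then \eqref{rh} holds for $q^*$, and Gehring's lemma contradicts the definition of $q^*$. Thus \eqref{rh} holds for every $q\in[2,p)$.

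\subsubsection{The endpoint}
By scaling we may assume that $B$ is the unit disc and $m_{2B}|Df|^2=1$. Put $L_1=2K-1>K$, and fix $r$ with
$$
\max\{p-1,\,q_{L_1}\}<r<p.
$$
In this part the positive constants $C$ and $c$ depend only on $K$.

By \eqref{rh}, a covering argument and Morrey's inequality, $\|Df\|_{L^r(\frac32B)}\leqslant C$ and $|f-f(0)|\leqslant C$ on $\frac32B$. Let $g_0=\vf\,(f-f(0))$, where $\vf$ is now a cutoff function for $B\subset\frac32B$. As in \eqref{cut}, we get $\|Dg_0\|_r+\|\E(Dg_0)\|_r\leqslant C$.

Fix $\tau\geqslant1$. By \eqref{Elip}, every sufficiently fine mollification $g$ of $g_0$ satisfies
$$
\|Dg\|_2+\|Dg\|_r\leqslant C,\qquad\|\E(Dg)-\E(Dg_0)\|_{r/2}\leqslant1/\tau.
$$
We use the notation of Section \ref{s:apriori} for such a $g$, and prove that $V(2\tau)\leqslant C\tau^{-p}$.

\textit{Step 1: the size of a maximizer.} Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|Dg|$. We recall the standard inequality $|g(x)-g(y)|\leqslant C|x-y|(\mathcal M(x)+\mathcal M(y))$, see \cite{Le}. It shows that $\{\mathcal M>ct\}$ is $t$-admissible for every $L>K$, if $c$ is small. By the maximal theorem, $\B_L(t)\geqslant-Ct^{2-r}$. On the other hand, for a maximizer $U$,
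$$
\B_L(t)\leqslant\int\big(\mu_L\Theta-\tfrac12t^2\big)_+-\tfrac12t^2|U|\leqslant Ct^{2-r}-\tfrac12t^2|U|.
$$
Therefore $|U|\leqslant Ct^{-r}$, and H\"older's inequality gives
\begin{equation}\label{err}
\int_U\E\;\leqslant\;C\big(t^{1-r}+\tau^{-1}t^{2-r}\big).
\end{equation}

\textit{Step 2: $L$ close to $K$.} By \eqref{d2} and \eqref{err}, and since $p_L<p$,
$$
\D\B_L(t)\geqslant(q_L-2)\B_L(t)-Ct^{1-r}\qquad\text{for }1\leqslant t\leqslant\tau.
$$
We have $\B_L(1)\leqslant C$, $q_L<p$ and $r>p-1$. So Lemma \ref{bell}(3) gives $t^{q_L-2}\B_L(t)\leqslant C$ on $[1,\tau]$, uniformly in $L>K$.

A set $U$ that is $t$-admissible for $L_1$ is also $t$-admissible for every $L\in(K,L_1)$. Letting $L\downarrow K$, we conclude that every such set satisfies
\begin{equation}\label{Kb}
K\int_U\Theta-t^2|U|\leqslant Ct^{2-p},\qquad1\leqslant t\leqslant\tau.
\end{equation}

\textit{Step 3: $L=L_1$.} For all real $a$ and $b$,
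$$
\frac2{L_1-1}(L_1a-b)=p\,(\mu_{L_1}a-b)-p_{L_1}(Ka-b).
$$
Apply this with $a=\int_U\Theta$ and $b=t^2|U|$, where $U$ is a maximizer for $\B_{L_1}(t)$. By \eqref{d1}, \eqref{err} and \eqref{Kb},
$$
\D\B_{L_1}(t)\geqslant p\,\B_{L_1}(t)-Ct^{2-p}\qquad\text{for }1\leqslant t\leqslant\tau.
$$
Lemma \ref{bell}(3) with $\gamma=p$ gives $\tau^p\B_{L_1}(\tau)\leqslant C\tau^2$.

\textit{Step 4: the level set.} Write $q=q_{L_1}$. For $t\geqslant\tau$, formulas \eqref{d2} and \eqref{err} give
$$
\D\B_{L_1}(t)\geqslant(q-2)\B_{L_1}(t)+c\,t^2V(t)-C\tau^{-1}t^{2-r}.
$$
Apply Lemma \ref{bell}(3) with $a=\tau$ and $b$ large. Since $r>q$ and $r+1>p$,
$$
c\int_\tau^{2\tau}t^{q-1}V(t)\,dt\leqslant\tau^{q-2}\B_{L_1}(\tau)+C\tau^{q-1-r}\leqslant C\tau^{q-p}.
$$
Hence $V(2\tau)\leqslant C\tau^{-p}$.

Letting $g\to g_0$, we get $|\{x\in B\colon|Df|>2\tau\}|\leqslant C\tau^{-p}$. This is \eqref{weak} for $t\geqslant2$. For $t<2$ the estimate is trivial.

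\subsubsection{Sharpness}
Since $\omega$ has comass one, there is a linear isometry $R\colon\R^2\to\R^m$ with $J(R)=1$. The map $f(z)=R(z|z|^{1/K-1})$ has $|Df|=|z|^{1/K-1}$ and $J(Df)=|Df|^2/K$. Thus it is a $K$-quasiregular $\omega$-curve, and $|Df|^p=|z|^{-2}$ is not integrable near the origin. \qed

\subsection{Proof of Lemma \ref{alg}}\label{s:alg}
Let $R\colon\C\to\C^N$ be the complex-linear isometry with $Re=w$, and put $P=R^TA$. This is a real $2\times2$ matrix with $|P|<1$. In the basis $(e,ie)$, the vector $(\mathrm{Id}-P)v$ has coordinates $(0,\ e\wedge v-\omega(w,Av))$, and the first coordinate of $(\mathrm{Id}-P)e$ is $1-w\cdot Ae$. Hence
$$
\det(\mathrm{Id}-P)\,(e\wedge v)=(1-w\cdot Ae)\big(e\wedge v-\omega(w,Av)\big).
$$
It remains to show that $p_L\det(\mathrm{Id}-P)\geqslant1-\lambda$. This is clear for $\lambda=1$, and also for $\lambda=0$, when $A=0$. Assume that $0<\lambda<1$.

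Choose an orthonormal basis $(e',ie')$ that diagonalizes the symmetric part of $P$. Let $a,b\in(-1,1)$ be the diagonal entries. The off-diagonal entries of $P$ are then opposite to each other, so
$$
\det(\mathrm{Id}-P)\geqslant(1-a)(1-b).
$$
Put $w'=Re'$, $u_1=Ae'$ and $u_2=-iA(ie')$. Then
$$
a=w'\cdot u_1,\qquad b=w'\cdot u_2,\qquad|u_1|,|u_2|\leqslant|A|,\qquad u_1\cdot u_2=J(A).
$$
Let $\alpha=1-b$, $\beta=1-a$, $S=\alpha+\beta$ and $\Pi=2\alpha\beta>0$. Then $w'\cdot(\alpha u_1+\beta u_2)=S-\Pi$, and therefore
\begin{align*}
(S-\Pi)^2&\leqslant|\alpha u_1+\beta u_2|^2\leqslant|A|^2(\alpha-\beta)^2+\big(|A|^2+J(A)\big)\Pi\\
&\leqslant\lambda(S^2-2\Pi)+\big(1+\tfrac1L\big)\lambda\Pi=\lambda S^2-\big(1-\tfrac1L\big)\lambda\Pi.
\end{align*}
The minimum of $(S-\Pi)^2-\lambda S^2$ over all real $S$ is $-\frac\lambda{1-\lambda}\Pi^2$. It follows that $\Pi\geqslant(1-\frac1L)(1-\lambda)$, which says that $p_L\,\alpha\beta\geqslant1-\lambda$. \qed

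\subsection{Proof of Lemma \ref{cover}}\label{s:cover}
Dividing $g$ by $t$ and $\lambda$ by $t^2$, we may assume that $t=1$. Let $G=\R^2\setminus U$. By \eqref{lam} there is $\kappa\in(0,1)$ such that $|Dg|\leqslant1-\kappa$ on $G$. Constants in this section may depend on $g$ and $\kappa$, but not on $\delta$.

We use Kirszbraun's theorem, that a $1$-Lipschitz map from a subset of one Euclidean space into another has a $1$-Lipschitz extension to the whole space. We also use Rademacher's theorem and the area formula for Lipschitz maps. See \cite[2.10.43, 3.1.6, 3.2.5]{Fe}.

Let $h\colon\R^2\to\C^N$ be a $1$-Lipschitz extension of $g|_G$. Both $g$ and $h$ are Lipschitz with compact support, so $\int J(Dg)=\int J(Dh)=0$. Also $Dh=Dg$ almost everywhere on $G$. Hence
\begin{equation}\label{null}
\int_U(1-J(Dg))=\int_U(1-J(Dh)),\qquad\text{where }1-J(Dh)\geqslant0\text{ a.e.}
\end{equation}

\subsubsection{The sets $U_\delta$}
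Let $0<\delta<\kappa/2$. Call $(x,y)\in G\times G$ a \textit{bad pair} if $|g(x)-g(y)|>(1-\delta)|x-y|$. Since $Dg$ is uniformly continuous, there is $r_0>0$ such that all bad pairs have $|x-y|>r_0$. They also have $|x-y|\leqslant4\|g\|_\infty$, and one of the two points is in the support of $g$. So they stay in a fixed compact set.

Let $N_\delta$ be the set of $x\in G$ for which there is a bad pair $(x,y)$ whose midpoint $z$ satisfies
\begin{equation}\label{half}
|g(x)-h(z)|>(1-\delta)|x-z|.
\end{equation}
We call such a $y$ a \textit{witness} for $x$. The set $N_\delta$ is bounded and relatively open in $G$. By the triangle inequality it contains at least one point of every bad pair. Therefore
$$
U_\delta=U\cup N_\delta\cup\{\lambda>(1-\delta)^2\}
$$
is $(1-\delta)$-admissible. The last of the three sets contributes at most $2\delta\,|\{(1-\delta)^2<\lambda<1\}|=o(\delta)$ to $\int_{U_\delta\setminus U}(1-\lambda)$. In view of \eqref{null}, we have to prove that
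\begin{equation}\label{goal}
\limsup_{\delta\to0}\frac1\delta\int_{N_\delta}(1-\lambda)\leqslant p_L\int_U(1-J(Dh)).
\end{equation}

\subsubsection{Geometry of taut segments}
Put
$$
\Delta(x,z)=|x-z|-|g(x)-h(z)|.
$$
Then $\Delta(x,z)\geqslant0$ whenever $x\in G$. Consider pairs with $x\in G$, $|x-z|\geqslant r_0/2$ and $|g(x)-h(z)|\geqslant r_0/4$. For them define
$$
e=\frac{x-z}{|x-z|},\qquad w=\frac{g(x)-h(z)}{|g(x)-h(z)|},\qquad\nu(x,z)=e-Dg(x)^Tw.
$$
We have $|\nu|\leqslant2$ and $\nu\cdot e=1-w\cdot Dg(x)e\geqslant\kappa$. By Taylor's formula there is $r_1>0$ such that, uniformly over these pairs,
\begin{equation}\label{taylor}
\Delta(x',z)=\Delta(x,z)+\nu(x,z)\cdot(x'-x)+O(|x'-x|^2),\qquad|x'-x|\leqslant r_1.
\end{equation}

Call $(x,y)\in G\times G$, and also the segment $[x,y]$, \textit{taut} if $x\ne y$ and $\Delta(x,y)=0$. Taut pairs are bad for every $\delta$, and they form a compact set $T$. On a taut segment the map $h$ is affine and isometric, by strict convexity of the Euclidean norm. In particular $\nu(x,z)=\nu(x,y)$ for the midpoint $z$. By \eqref{taylor}, every $(x,y)\in T$ satisfies
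\begin{equation}\label{side}
\nu(x,y)\cdot(x'-x)\geqslant-C|x'-x|^2\qquad\text{for }x'\in G,\ |x'-x|\leqslant r_1.
\end{equation}

We distinguish two kinds of special points.
\begin{itemize}
\item A point $x$ is a \textit{corner} if there are taut pairs $(x,y_1)$ and $(x,y_2)$ for which $\nu(x,y_1)$ and $\nu(x,y_2)$ are linearly independent.
\item A point $x\in G$ is \textit{inner} if it lies in the interior of a taut segment $[y_1,y_2]$. In this case $(x,y_1)$ and $(x,y_2)$ are taut, and $\nu(x,y_1)=-\nu(x,y_2)$.
\end{itemize}
Let $\Ch\subset T$ consist of the pairs whose segment is not contained in a longer taut segment, and whose interior does not meet the interior of a non-parallel taut segment. The set $T\setminus\Ch$ is $\sigma$-compact, so $\Ch$ is Borel. It is invariant under $(x,y)\mapsto(y,x)$.

\begin{lemma}\label{geo}
(1) There are at most countably many corners.

(2) If $(x,y)$ is taut and $x$ is neither a corner nor inner, then $y\in[x,y^*]$ for some $(x,y^*)\in\Ch$.

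(3) Different segments of $\Ch$ have disjoint interiors.

(4) The set $\Ch$ is a finite disjoint union of bi-Lipschitz images of bounded Borel subsets of $\R$.
\end{lemma}

\begin{proof}
(1) If $x$ is a corner, then by \eqref{side} there are $\rho>0$ and a closed sector $\Gamma$ of opening less than $\pi$ such that $G\cap B(x,\rho)\subset x+\Gamma$. We may choose $(\rho,\Gamma)$ from a countable family. Since $\Gamma\cap(-\Gamma)=\{0\}$, two corners with the same $(\rho,\Gamma)$ are at distance at least $\rho$.

(2) Take a longest taut segment containing $[x,y]$. As $x$ is not inner, it has the form $[x,y^*]$. Suppose that its interior meets the interior of a non-parallel taut segment $[x_1,y_1]$. Let $e,e_1$ be the directions of the two segments and $w,w_1$ the directions of their images. The Lipschitz condition near the crossing point gives $|sw-s_1w_1|\leqslant|se-s_1e_1|$ for all small $s,s_1$ of either sign. Hence $w\cdot w_1=e\cdot e_1$.

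It follows that on the union of the two segments, $h$ agrees with an affine isometry. Let $R$ be its linear part. Then $(x,x_1)$ is taut. The vectors $\nu(x,y^*)$ and $\nu(x,x_1)$ are the images of two independent vectors under $\mathrm{Id}-Dg(x)^TR$, which is invertible. So $x$ is a corner, contrary to the assumption.

(3) For non-parallel segments this is part of the definition. If two collinear taut segments overlap in an interval, then their union is taut, so two such segments of $\Ch$ coincide.

(4) Since $T$ is compact, it is enough to consider the part of $\Ch$ in a small neighborhood of a given taut pair. Choose coordinates $(X_1,X_2)$ in which this pair is $(\pm a,0)$. Each nearby segment lies on a line $X_2=\xi+\theta X_1$ with $\theta$ small, and contains in its interior the part of this line where $|X_1|\leqslant a/2$. By (3), two nearby segments $(x,y)$ and $(x',y')$ of $\Ch$ satisfy $|\theta-\theta'|\leqslant2|\xi-\xi'|/a$. Therefore
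$$
|e\wedge(x'-x)|\leqslant C|\xi-\xi'|,\qquad e=\frac{x-y}{|x-y|}.
$$
Apply \eqref{side} to both pairs and use the continuity of $\nu$. If the neighborhood is small enough, we get $|\nu(x,y)\cdot(x'-x)|\leqslant\frac\kappa2|x'-x|$. Since $\nu\cdot e\geqslant\kappa$ and $|\nu|\leqslant2$, this implies
$$
|x'-x|\leqslant C|e\wedge(x'-x)|\leqslant C|\xi-\xi'|.
$$
The same bound holds for $|y'-y|$. Conversely, $\xi$ is a smooth function of $(x,y)$.
\end{proof}

\subsubsection{The integral over the segments}
Choose one orientation of each segment of $\Ch$ in a Borel way, for example by requiring $\arg(x-y)\in[0,\pi)$. By Lemma \ref{geo}(4), these pairs have an injective Lipschitz parametrization $\xi\mapsto(x(\xi),y(\xi))$ by a bounded Borel set $\Xi^+\subset\R$. Parametrize the reversed pairs in the same way by a disjoint translate $\Xi^-$ of $\Xi^+$, and put $\Xi=\Xi^+\cup\Xi^-$. We write $\ell=|x-y|$, and $e$, $w$, $\nu$ for the vectors attached to $(x(\xi),y(\xi))$.

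Almost every $\xi$ is a density point of $\Xi$ at which the derivatives $\dot x$ and $\dot y$ exist. At such a point,
\begin{equation}\label{tang}
\nu(x,y)\cdot\dot x=0,\qquad\nu(y,x)\cdot\dot y=0,\qquad(e\wedge\dot x)(e\wedge\dot y)\geqslant0.
\end{equation}
The two equalities follow from \eqref{side} by approaching $\xi$ from both sides. If the inequality failed, the nearby segments would cross $[x,y]$ near an interior point, contradicting Lemma \ref{geo}(3).

Choose $\sigma=\pm1$ so that $\sigma\,e\wedge\dot x\geqslant0$ and $\sigma\,e\wedge\dot y\geqslant0$. If both numbers vanish, then $\dot x=\dot y=0$ by \eqref{tang}, and the choice does not matter. Put
$$
d=\sigma\big(e\wedge\dot x-\omega(w,Dg(x)\dot x)\big),\qquad d'=\sigma\big(e\wedge\dot y-\omega(w,Dg(y)\dot y)\big).
$$
Reversing a pair changes the signs of $e$, $w$ and $\sigma$, so it interchanges $d$ and $d'$.

\begin{lemma}\label{def-lem}
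We have $\displaystyle\frac12\int_\Xi\ell\,d\;d\xi\leqslant\int_U(1-J(Dh))$.
\end{lemma}

\begin{proof}
The map $\Psi(\xi,s)=(1-s)x(\xi)+sy(\xi)$ is Lipschitz, and is injective on $\Xi^+\times(0,1)$ by Lemma \ref{geo}(3). Let $Z$ be its image. The Jacobian of $\Psi$ is $\ell\,e\wedge((1-s)\dot x+s\dot y)$. It has sign $\sigma$, unless $\dot x=\dot y=0$. Moreover,
$$
h\circ\Psi=(1-s)g(x)+sg(y).
$$
By the area formula, $h$ is differentiable at $\Psi(\xi,s)$ for almost every $(\xi,s)$ at which the Jacobian is nonzero. At these points the chain rule gives
$$
\big(1-J(Dh)\circ\Psi\big)\,|\det D\Psi|=\ell\,\big((1-s)d+sd'\big).
$$
Where $\dot x=\dot y=0$, the right side vanishes, as does the Jacobian. Integrating,
$$
\int_Z(1-J(Dh))=\frac12\int_{\Xi^+}\ell\,(d+d')\,d\xi=\frac12\int_\Xi\ell\,d\;d\xi.
$$
Finally, $|Dh|=1$ almost everywhere on $Z$, while $|Dh|=|Dg|<1$ almost everywhere on $G$. So $Z\subset U$ up to a null set, and $1-J(Dh)\geqslant0$ on the rest of $U$.
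\end{proof}

\subsubsection{The size of $N_\delta$}
Divide the unit circle into finitely many closed arcs of length at most $\kappa/4$. Choose the endpoints so that $e(\xi)$ is an endpoint only for a null set of $\xi$. This is possible because at most countably many directions are taken on a set of positive measure.

Fix one of the arcs, $\Gamma$, and a vector $u\in\Gamma$. Whenever $e\in\Gamma$, we have $\nu\cdot u\geqslant\kappa/2$. Let $N_\delta^\Gamma$ be the set of $x\in N_\delta$ having a witness $y$ with $(x-y)/|x-y|\in\Gamma$. It is $\sigma$-compact. Let $X^\Gamma$ be the set of first points of taut pairs with direction in $\Gamma$. We estimate $N_\delta^\Gamma$ on the lines parallel to $u$.

\textit{A uniform bound.} Let $x\in N_\delta^\Gamma$, and let $z$ be the midpoint in \eqref{half}. Then $\Delta(x,z)\leqslant C\delta$. By \eqref{taylor} there are constants $C_1$ and $r_2>0$ such that $\Delta(x-su,z)<0$, and hence $x-su\notin G$, for $C_1\delta\leqslant s\leqslant r_2$. So two points of $N_\delta^\Gamma$ on a line parallel to $u$ are at distance less than $C_1\delta$ or more than $r_2$. As the sets are uniformly bounded, each such line meets $N_\delta^\Gamma$ in a set of length at most $C\delta$. In the same way, \eqref{side} shows that each such line meets $X^\Gamma$ in a finite set.

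\textit{The limit on one line.} Let $\Lambda$ be a line parallel to $u$ that contains no corner. By Lemma \ref{geo}(1), this excludes only countably many lines. Let $\delta_k\to0$, and let $x_k\in N_{\delta_k}^\Gamma\cap\Lambda$ have witnesses $y_k$, with directions in $\Gamma$, and midpoints $z_k$. Along a subsequence, $(x_k,y_k)$ converges to a taut pair $(x,y)$ with direction in $\Gamma$. In particular $x\in X^\Gamma\cap\Lambda$.

Write $x_k=x+s_ku$ and $\nu=\nu(x,y)$. By \eqref{side}, $s_k\geqslant0$ for large $k$. Also $\nu(x_k,z_k)\to\nu$, so \eqref{taylor} and \eqref{half} give
$$
0\leqslant\Delta(x,z_k)=\Delta(x_k,z_k)-s_k\big(\nu\cdot u+o(1)\big)\leqslant\delta_k|x_k-z_k|-s_k\big(\nu\cdot u+o(1)\big).
$$
Hence
$$
\limsup_{k\to\infty}\frac{s_k}{\delta_k}\leqslant\frac{|x-y|}{2\,\nu\cdot u}.
$$
Suppose first that $x$ is inner. Since it is not a corner, one of the two opposite vectors $\nu(x,y_1)$, $\nu(x,y_2)$ is a negative multiple of $\nu$. Then \eqref{side} also gives $s_k\leqslant0$, so $s_k=0$ for large $k$. If $x$ is not inner, we replace $y$ by the point $y^*$ of Lemma \ref{geo}(2). This keeps the direction and $\nu$, and does not decrease $|x-y|$.

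Thus, as $\delta\to0$, the set $N_\delta^\Gamma\cap\Lambda$ concentrates near the finitely many points of $X^\Gamma\cap\Lambda$. Near an inner point its length is zero. Near any other point $x$ its length is at most $\delta$ times the supremum of $\ell/(2\,\nu\cdot u)$ over the pairs $(x,y^*)\in\Ch$ with direction in $\Gamma$, plus $o(\delta)$. Bounding the supremum by the sum and using the continuity of $\lambda$, we obtain
$$
\limsup_{\delta\to0}\frac1\delta\int_{N_\delta^\Gamma\cap\Lambda}(1-\lambda)\;\leqslant\sum_{\substack{\xi\in\Xi\\ x(\xi)\in\Lambda,\ e(\xi)\in\Gamma}}\frac{(1-\lambda(x))\,\ell}{2\,\nu\cdot u}.
$$

\textit{Integration over the lines.} The uniform bound allows us to use the reverse Fatou lemma. The area formula for the function $\xi\mapsto u\wedge x(\xi)$ then gives
$$
\limsup_{\delta\to0}\frac1\delta\int_{N_\delta^\Gamma}(1-\lambda)\;\leqslant\;\int_{\{e(\xi)\in\Gamma\}}\frac{(1-\lambda(x))\,\ell}{2}\cdot\frac{|u\wedge\dot x|}{\nu\cdot u}\,d\xi.
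$$
By \eqref{tang}, $\dot x$ is orthogonal to $\nu$. Therefore
$$
\frac{|u\wedge\dot x|}{\nu\cdot u}=\frac{|e\wedge\dot x|}{\nu\cdot e}=\frac{\sigma\,e\wedge\dot x}{1-w\cdot Dg(x)e}.
$$
The orthogonality also says that $e\cdot\dot x=w\cdot Dg(x)\dot x$. So Lemma \ref{alg} applies with $A=Dg(x)$, $\lambda=\lambda(x)$ and $v=\sigma\dot x$. It shows that the last integrand is at most $\frac12p_L\,\ell\,d$. Summing over the arcs and using Lemma \ref{def-lem}, we get
$$
\limsup_{\delta\to0}\frac1\delta\int_{N_\delta}(1-\lambda)\;\leqslant\;\frac{p_L}2\int_\Xi\ell\,d\;d\xi\;\leqslant\;p_L\int_U(1-J(Dh)).
$$
This is \eqref{goal}. It completes the proof of Lemma \ref{cover}, and with it the proofs of Theorems \ref{apriori} and \ref{main}. \qed

\end{document}
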